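# Geometric designs do not have minimum p-rank: a disproof of Hamada's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamada conjectured in 1973 that the design of points and $d$-dimensional subspaces of $PG(n,q)$ or $AG(n,q)$ has the smallest $p$-rank among all designs with its parameters. Non-geometric designs of equal rank were known, but the inequality remained open. We show that it is false, beginning with a simple 2-(341,21,21) design. For every prime power $q$ and all large $n$, it fails for every $d$ with $2\le d\le n-2$, in both the projective and the affine case. This range of $d$ is best possible for $q=2$.

## 1. Introduction

Throughout, $q=p^t$ with $p$ prime, and a *design* is a 2-$(v,k,\lambda)$ design. It is *simple* if it has no repeated blocks. Its *code* is the $\mathbb F_p$-span of the incidence vectors of its blocks. We write $\operatorname{rk}$ for the dimension of the code (the $p$-rank), and $\operatorname{cork}=v-\operatorname{rk}$.

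The *geometric designs* $PG_d(n,q)$ and $AG_d(n,q)$ have as blocks the $d$-dimensional subspaces of projective and affine $n$-space. Both have $\lambda={n-1\brack d-1}$, a Gaussian binomial coefficient.

Hamada [H73] conjectured that every design with the parameters of a geometric design $\mathcal G$ has rank at least $\operatorname{rk}\mathcal G$, with equality only if it is isomorphic to $\mathcal G$. The inequality says that finite geometry codes have the largest dimension among the majority-logic decodable codes obtained from designs with these parameters.

**Previous results.** The conjecture holds for:

- $PG_{n-1}(n,2)$ and $AG_{n-1}(n,2)$ (Hamada and Ohmori [HO]);
- $PG_1(n,2)$ and $AG_1(n,3)$ (Doyen, Hubaut and Vandensavel [DHV]);
- $AG_2(n,2)$ when compared only with 3-designs (Teirlinck [Te]).

The known counterexamples concern the case of equality. There are sporadic ones for $PG_2(4,2)$ and $AG_3(5,2)$ [T86]. There are infinite families for $PG_d(2d,p)$ (Jungnickel and Tonchev [JT]) and $AG_{d+1}(2d+1,2)$ (Clark, Jungnickel and Tonchev [CJT]). Over non-prime fields only two were known, both for $AG_2(3,4)$. They were found in [HLT] and reconstructed in [T16] and [JZT].

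The inequality itself is called the *weak Hamada conjecture*; see Kothari and Manohar [KM] for its recent status and its connection with locally correctable codes. To my knowledge, no simple design violating it was known.

**New results.**

**Theorem 1.** *For every prime power $q\ge4$ there is a simple design with the parameters of $PG_2(4,q)$ and strictly smaller $p$-rank. For $q=4$ it is a 2-(341,21,21) design of 2-rank at most 142, whereas $PG_2(4,4)$ has 2-rank 146.*

**Theorem 2.** *For every prime power $q$ there is an $n_0(q)$ with the following property. Let $n\ge n_0(q)$ and $2\le d\le n-2$, and let $\mathcal G$ be $PG_d(n,q)$ or $AG_d(n,q)$. Then there is a simple design with the parameters of $\mathcal G$ and strictly smaller $p$-rank.*

The design $AG_1(n,2)$ is determined by its parameters. Together with [HO] and [DHV], Theorem 2 therefore shows that for $q=2$ and large $n$, Hamada's inequality holds exactly when $d\in\{1,n-1\}$.

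The inequality can fail by a wide margin.

**Theorem 3.** *Fix $q$, and let $\mathcal G$ be $PG_d(n,q)$ or $AG_d(n,q)$.*

*(a) For every $\varepsilon>0$ there is a $\delta>0$ such that, for large $n$ and $\varepsilon n\le d<n$, some simple design with the parameters of $\mathcal G$ has rank at most $q^{(1-\delta)n}$. In contrast, $\operatorname{rk}\mathcal G\ge q^{n-2}$ when $d\le n/2$ and $n$ is large.*

*(b) For fixed $d\ge2$ and $n\to\infty$, some simple design with the parameters of $\mathcal G$ has corank $\Omega(n^{q^d-2})$. In contrast, $\operatorname{cork}\mathcal G=O(n^{d(q-1)})$.*

**Method.** Flats over an extension field span a much smaller code than flats of the same size over $\mathbb F_q$. For suitable affine parameters, repeating them gives a design of small rank that is not simple. The work lies in obtaining simple designs, projective parameters, and all $n$ and $d$. Our main construction changes each block outside a fixed subspace and keeps its intersection with that subspace. Regluing blocks along a hyperplane is a classical idea, and it also underlies the polarity designs of [JT].

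We write $c=n-d$ throughout. Constants may depend on $q$.

## 2. Ranks of the geometric designs

We use three classical formulas, due to Hamada and Delsarte; see [H68], [H73] and [AK, Chapter 5]. Let $D_N(a)$ be the coefficient of $x^a$ in $(1+x+\dots+x^{p-1})^N$. With subscripts modulo $t$,

$$\operatorname{rk}PG_d(n,q)=1+\sum_{1\le s_0,\dots,s_{t-1}\le c}\ \prod_{j=0}^{t-1}D_{n+1}(ps_{j+1}-s_j),\tag{1}$$

$$\operatorname{rk}PG_d(n,q)=\operatorname{rk}AG_d(n,q)+\operatorname{rk}PG_d(n-1,q).\tag{2}$$

Finally, $\operatorname{rk}AG_d(n,q)$ is the number of $n\times t$ arrays with entries in $\{0,\dots,p-1\}$ whose column sums $\sigma_0,\dots,\sigma_{t-1}$ satisfy

$$\sum_{i=0}^{t-1}p^i\sigma_{i+j}\le c(q-1)\quad\text{for every }j.\tag{3}$$

**Lemma 4.** *Let $\mathcal G$ be $PG_d(n,q)$ or $AG_d(n,q)$, and let $Q$ be a power of $p$.*

*(a) If $K$ is fixed, $d\le n/2+K$ and $n$ is large, then $\operatorname{rk}\mathcal G\ge q^{n-2}$.*

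*(b) $\operatorname{cork}\mathcal G\le(t+2)\binom{n+R}{R}$, where $R=d(q-1)$.*

*(c) $\operatorname{cork}AG_1(m,Q)\ge\binom{m+Q-2}{m}$.*

*(d) For each $m$ there is a $\delta>0$ such that $\operatorname{rk}AG_1(m,Q)\le Q^{(1-\delta)m}$ for large $Q$.*

*Proof.* (a) Condition (3) holds if every $\sigma_i\le c(p-1)$. By the central limit theorem, this is true for a proportion at least $2^{-t}-o(1)>q^{-2}$ of the $q^n$ arrays. The projective case follows from (2).

(b), (c) Replace each entry $a$ by $p-1-a$, and read each row cyclically from column $j$ as a number in base $p$. The $j$-th inequality in (3) fails exactly when these $n$ numbers have sum less than $R$. This proves (c), and also gives
$$\operatorname{cork}AG_d(n,q)\le t\binom{n+R-1}{n}.$$
Iterating (2) gives $\operatorname{cork}PG_d(n,q)\le t\binom{n+R}{R}+2q^d$. Finally, $q^d\le\binom{dq}{d}\le\binom{n+R}{R}$.

(d) This is the phenomenon behind the lifted Reed–Solomon codes of [GKS]. Write $Q=p^T$ and fix $\ell$ with $p^\ell>m$. If $\ell$ consecutive columns have all entries equal to $p-1$, then one of the sums in (3) is at least $mQ(1-p^{-\ell})>(m-1)Q$. Hence the rank is at most $Q^m(1-p^{-m\ell})^{\lfloor T/\ell\rfloor}$. ∎

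## 3. Proof of Theorem 1

Put $k=q^2+q+1$. The space $PG(3,q)$ has $(q^2+1)k$ lines, and the plane $AG(2,q^2)$ has $q^2+1$ parallel classes. Distribute the lines of $PG(3,q)$ among the parallel classes, $k$ to each, in any way.

The point set of the design is the disjoint union of $AG(2,q^2)$ and $PG(3,q)$. The blocks are:

- the planes of $PG(3,q)$;
- the sets $\ell\cup L$, where $L$ is a line of $PG(3,q)$ and $\ell$ is an affine line in the class to which $L$ was assigned.

The blocks are distinct and have size $k$. Two affine points determine $\ell$, and there are $k$ choices for $L$. For an affine point and a projective point there are $k$ choices for $L$, and each determines $\ell$. Two projective points lie in $q+1$ planes and in $q^2$ blocks $\ell\cup L$. So this is a simple design with the parameters of $PG_2(4,q)$.

A plane is the sum of its lines modulo $p$. The rank is therefore at most
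$$\operatorname{rk}AG_1(2,q^2)+\operatorname{rk}PG_1(3,q).$$
By (1) and (2), for $q=4$ this is $81+61=142$, while $\operatorname{rk}PG_2(4,4)=146$.

For general $q$, put $\alpha=\binom{p+1}{2}^2$ and $M_N=(D_N(pj-i))_{1\le i,j\le2}$. By (1) and (2), we must show that
$$\operatorname{tr}M_5^t-\operatorname{tr}M_4^t>\alpha^t.$$

For $p=2$ we have $\alpha=9$ and
$$M_5=\begin{pmatrix}5&10\\1&10\end{pmatrix},\qquad M_4=\begin{pmatrix}4&4\\1&6\end{pmatrix}.$$
The eigenvalues are $(15\pm\sqrt{65})/2$ and $5\pm\sqrt5$ respectively. The difference of the traces exceeds $11.5^t-7.3^t$, which exceeds $9^t$ for $t\ge3$.

Let $p$ be odd. Since $M_5\ge M_4$ entrywise, the difference is at least $x^t-y^t$, where
$$x=D_5(2p-2)=\frac{p(p+1)(11p^2-5p+6)}{24},\qquad y=D_4(2p-2)=\frac{p(2p^2+1)}3.$$
For $p=3$ we have $45^t-19^t>36^t$ when $t\ge2$. For $p\ge5$ we have $x-\alpha=p(p^2-1)(5p-6)/24>y$, which suffices for every $t\ge1$. ∎

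## 4. Removing repeated blocks

The *pair counts* of a family of blocks are the numbers of its blocks through each pair of distinct points.

**Lemma 5.** *Consider a design with $b$ blocks, and put $L=\lceil2\log_2b\rceil+1$. Let $X$ be a set of points, partitioned into cells of equal size, and let $\rho>0$. Suppose that some of the blocks are grouped into packets such that:*

1. *the blocks of each packet are distinct, and the pair counts of the packet are invariant under all permutations within cells;*
2. *each block $B$ of a packet contains at most half of each cell, and $|B\cap X|\ge\max(\rho|X|,8L)$.*

*Then we can apply a permutation of the points to each packet so that every block of a packet differs from all other blocks. The parameters of the design are unchanged, and its rank increases by at most $T=\lceil32L/\rho\rceil$.*

*Proof.* Let $s$ be the cell size. Choose $T$ ordered pairs $(x,x')$ independently, with $x$ uniform in $X$ and $x'$ uniform in the cell of $x$.

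Fix a block $B$ of a packet. Go through the pairs in order, and keep a pair if $x\in B$, $x'\notin B$, and it is disjoint from all pairs already kept. While fewer than $L$ pairs have been kept, the number of acceptable pairs is at least
$$|B\cap X|s/2-2Ls\ge|B\cap X|s/4.$$
So the next pair is kept with probability at least $\rho/4$. By the Chernoff bound, fewer than $L$ pairs are kept with probability at most $e^{-L}<1/b$.

We can therefore fix $T$ pairs for which every such $B$ keeps at least $L$. Let $\Gamma$ be the group generated by the corresponding transpositions. Every block of a packet has a $\Gamma$-orbit of size at least $2^L>b^2$.

Treat the packets in turn. By the union bound, some $\gamma\in\Gamma$ maps no block of the packet to a block currently outside it. Apply $\gamma$ to the packet. Pair counts are preserved, and each incidence vector changes by a linear combination of the $T$ vectors $1_{\{x\}}-1_{\{x'\}}$. ∎

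## 5. The fibre construction

Let $\mathcal G$ be $PG_d(n,q)$ or $AG_d(n,q)$. Write $\mathbb F_q^{n+1}=V_0\oplus V_1$, where $\dim V_0=N\le n$ and $\dim V_1=u=n+1-N$. Blocks correspond to $(d+1)$-dimensional vector subspaces $U$. In the affine case we delete a hyperplane containing $V_0$.

Let $Y$ be a set of vectors representing the points of $\mathcal G$ in $PG(V_1)$. For $y\in Y$, the *fibre* $F_y=\{\langle y+x\rangle:x\in V_0\}$ is identified with $V_0$. The point set is the disjoint union of the fibres and a set $E$. Here $E=PG(V_0)$ in the projective case and $E=\emptyset$ in the affine case.

The *kernel* of a block $U$ is $A=U\cap V_0$. It has dimension at least $N-c$, and the block meets each fibre in a coset of $A$ or not at all. Let $\mathcal B_A$ be the set of blocks with kernel $A$.

The maps $y+x\mapsto y+x+\varphi(y)$, for $\varphi\in\operatorname{Hom}(V_1,V_0)$, preserve $\mathcal B_A$. They act transitively on $F_y$, and on $F_y\times F_{y'}$ for $y\ne y'$. The group $GL(V_0)$, acting trivially on $V_1$, preserves each fibre and permutes the sets $\mathcal B_A$. Hence:

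$(*)$ *The number of blocks of $\mathcal B_A$ through a point of a fibre, or through two points in different fibres, depends only on those fibres and on $\dim A$.*

**Substitution.** Let $\tau$ be a dimension-preserving map on the subspaces of $V_0$. Choose $g_A\in GL(V_0)$ with $g_AA=\tau(A)$, and replace each $B\in\mathcal B_A$ by
$$B'=(B\cap E)\cup(g_AB\setminus E).\tag{4}$$

This preserves block sizes. By $(*)$, it preserves the count of every pair that does not lie in a single fibre. For a pair in one fibre with difference $x$, the count changes from
$$\sum_{A:\,x\in A}r_{\dim A}\qquad\text{to}\qquad\sum_{A:\,x\in\tau(A)}r_{\dim A},\tag{5}$$
where $r_{\dim A}$ is the number of blocks of $\mathcal B_A$ through a point of that fibre.

In the projective case $B'\cap E$ determines $A$, so $B'$ determines $B$. The new blocks are then distinct.

**Covers.** Identify $V_0$ with $\mathbb F_{q^N}$. Let $1\le j\le N$ and $g=\gcd(N,j)$. Let $A$ be an $\mathbb F_{q^g}$-subspace of $\mathbb F_q$-dimension $j$. We call the set $\mathcal O_j=\{aA:a\in\mathbb F_{q^N}^*\}$ a *cover*.

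Every nonzero vector lies in the same number of members of $\mathcal O_j$. The size of $\mathcal O_j$ divides $(q^N-1)/(q^g-1)$. This number divides ${N\brack j}$, because
$$(q^j-1){N\brack j}=(q^N-1){N-1\brack j-1}.$$
So we can let $\tau$ map the $j$-subspaces onto $\mathcal O_j$, taking each value equally often. If this is done for every $j$, the two sums in (5) are equal by double counting. Then (4) gives a design with the parameters of $\mathcal G$.

Assume $N>c$, and fix covers $\mathcal O_j$ for $N-c\le j\le N$. Define the following codes.

- $C$ is the code of $\mathcal G$.
- $C'\subseteq C$ is spanned by the blocks whose kernels belong to the covers.
- $C_0\subseteq\mathbb F_p^{V_0}$ is spanned by the cosets of the members of the covers.
- $\Delta\subseteq\mathbb F_p^{V_0}$ is spanned by the differences of parallel flats of codimension $c$.

Put $\kappa=\dim(\Delta+C_0)/C_0$. The restriction of $C'$ to any fibre lies in $C_0$.

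**Proposition 6.** *We have*
$$\dim C'\le2q^{n-N}\dim C_0\qquad\text{and}\qquad\dim C'\le\operatorname{rk}\mathcal G-u\kappa.$$
*There is a simple design with the parameters of $\mathcal G$ and rank at most $\dim C'+e$, where:*

- *$e=q^N$ in the projective case;*
- *$e=\beta cq^cn$ in the affine case, provided that $q^d\ge\beta n^2$.*

*The constant $\beta$ depends only on $q$.*

*Proof.* The first inequality follows from $|Y|\le2q^{n-N}$ once we know that a word of $C$ is determined by its restriction to the fibres. This is clear in the affine case. In the projective case we adopt the following convention, which we keep from now on: **$C'$ denotes the restriction to the union of the fibres of the subcode defined above.** The first inequality then holds in both cases. Restriction cannot increase dimension, so it suffices to prove the second inequality before restriction.

Choose a basis $y_1,\dots,y_u$ of $V_1$ in $Y$. For any $A$ of codimension $c$ in $V_0$ and any $x_1,\dots,x_u\in V_0$, the subspace
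$$A+\langle y_1+x_1,\dots,y_u+x_u\rangle$$
is a block meeting $F_{y_i}$ in $x_i+A$. Varying one $x_i$ at a time shows that the restriction of $C$ to these $u$ fibres contains $\Delta^u$. The restriction of the subcode lies in $C_0^u$. So the subcode has codimension at least $u\kappa$ in $C$.

Now apply (4). On the fibres, every new block agrees with a word of $C'$. In the projective case the design is simple and $|E|<q^N$, which proves the claim.

In the affine case the design consists of copies of the families $\bigcup_{A\in\mathcal O_j}\mathcal B_A$. The family with $j=N$ occurs once. Take each copy with $j<N$ as a packet, and take the fibres as cells. Condition 1 of Lemma 5 follows from $(*)$ and the uniformity of $\mathcal O_j$. Since $b\le q^{c(n+1)}$, condition 2 holds with $\rho=q^{-c}$ if $\beta$ is large enough. Lemma 5 then makes the design simple at a cost of at most $\beta cq^cn$. ∎

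## 6. Small d

The next lemma adapts the standard inflation of a design by transversal designs.

**Lemma 7.** *Let $\mathcal G$ have block size $k$, let $2\le d<n_1\le n/2$, and put*
$$N=n-n_1,\qquad\mu={n_1-1\brack d-1}q^{N(d-1)}.$$
*Let $\mathcal D$ be a design on $Y$, not necessarily simple, with block size $k$ and index $\lambda_0$ dividing $\mu$. Then there is a simple design with the parameters of $\mathcal G$ and corank at least $\operatorname{cork}\mathcal D$.*

*Proof.* The blocks of $\mathcal G$ with kernel $0$ avoid $E$ and meet each fibre at most once. They cover each pair in different fibres $\mu$ times: first choose the image of the block in $V_1$, then a linear map from that image to $V_0$ with two prescribed values. Delete these blocks.

Choose distinct $\theta_1,\dots,\theta_k\in V_0=\mathbb F_{q^N}$, and put
$$P=\{(a+b\theta_i)_{i=1}^k:a,b\in V_0\}\le V_0^k.$$
For a block $\{y_1,\dots,y_k\}$ of $\mathcal D$, identify $V_0^k$ with the transversals of $F_{y_1},\dots,F_{y_k}$. Each coset of $P$ covers every pair in two different ones of these fibres exactly once.

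Since $k\ge2d$ and $N\ge n/2$, the number of cosets is $q^{N(k-2)}\ge q^{n(d-1)}\ge\mu$. A block of $\mathcal D$ occurs at most $\lambda_0$ times. So we can insert $\mu/\lambda_0$ cosets for each occurrence without repetition. The result is a simple design with the required parameters.

Let $f$ be orthogonal to the code of $\mathcal D$. Consider the function equal to $f(y)$ on $F_y$ and to zero on $E$. It sums to zero on every inserted block. It also sums to zero on every retained block, since such a block meets each fibre in a multiple of $p$ points. ∎

Let $2\le d\le n/4$, and put $Q=q^d$, $m=\lfloor n/(2d)\rfloor$ and $n_1=dm$.

In the affine case take $\mathcal D=AG_1(m,Q)$, which has index 1.

In the projective case obtain $\mathcal D$ from $PG_d(n_1,q)$ by (4), using a hyperplane as $V_0$ and the cover $\mathcal O_d$ of one-dimensional $\mathbb F_Q$-subspaces. This design has index ${n_1-1\brack d-1}$. It has a single fibre, which each block meets in a line of $AG(m,Q)$ or not at all. Hence $\operatorname{cork}\mathcal D\ge\operatorname{cork}AG_1(m,Q)$.

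In both cases, Lemmas 7 and 4(c) give a simple design with the parameters of $\mathcal G$ and
$$\operatorname{cork}\ge\binom{m+Q-2}{m}.\tag{6}$$
Together with Lemma 4(b), this proves **Theorem 3(b)**.

**Proposition 8.** *There is an $\varepsilon>0$ such that the conclusion of Theorem 2 holds for $2\le d\le\varepsilon n$ and large $n$.*

*Proof.* Put $R=d(q-1)$. Choose $\varepsilon\le1/4$ so small that $\binom{n+R}{R}\le q^{n/9}$ whenever $d\le\varepsilon n$. We compare (6) with Lemma 4(b).

If $Q\ge m^2$, then (6) is at least $(Q/m)^m\ge Q^{m/2}\ge q^{n/8}$. This suffices.

Suppose $Q<m^2$ and $(q,d)\ne(2,2)$. Then $d=O(\log n)$ and $m=n^{1-o(1)}$. Also $Q-2\ge3R/2$: this is immediate for $d=2$, $q\ge3$ and for $d=3$, $q=2$, and follows in general by induction on $d$. With $j=\lceil3R/2\rceil$, the bound (6) is at least
$$(m/j)^j\ge n^{(3/2-o(1))R}>(t+2)(n+1)^R\ge\operatorname{cork}\mathcal G.$$

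Finally let $q=d=2$. By (3), $\operatorname{cork}AG_2(n,2)=n+1$, so (6) settles the affine case.

For the projective case, take the largest even $h$ with $n_1=3h-1\le n/2$. Identify $Y$ with $\mathbb F_8^h\setminus\{0\}$. For $\mathbb F_8$-independent vectors $a,b$, form the block
$$\{as+bs^2:s\in\mathbb F_8^*\},$$
taking one block for each class of seven pairs $(a\xi,b\xi^2)$, $\xi\in\mathbb F_8^*$.

For distinct nonzero $s,s'$, the vectors $(s,s^2)$ and $(s',s'^2)$ are independent. So these blocks cover each independent pair $42/7=6$ times, and cover no dependent pair. Add six copies of each one-dimensional $\mathbb F_8$-subspace with zero removed. This gives a design $\mathcal D$ with block size 7 and index 6. Since $h$ is even, 6 divides $\mu=(2^{3h-2}-1)2^N$.

On each block, a product of three distinct coordinates is a linear combination of $s^3,\dots,s^6$, so it sums to zero. Thus $\operatorname{cork}\mathcal D\ge\binom h3=\Omega(n^3)$, while $\operatorname{cork}\mathcal G=O(n^2)$. Apply Lemma 7. ∎

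## 7. Proof of Theorem 3(a)

**Lemma 9.** *For all $M$ and $\eta>0$ there is a $\delta>0$ with the following property. If $N$ is large and has no prime factor greater than $M$, there are covers $\mathcal O_j$ for $\eta N\le j\le N$ whose cosets together span a code of dimension at most $q^{(1-\delta)N}$.*

*Proof.* Given $j$, let $g=\gcd(N,j)$. Let $s$ be the largest divisor of $N$ with $g\mid s$ and $s\le j$. Either $s=N$, or multiplying $s$ by a prime factor of $N/s$ gives a number greater than $j$. Hence $N/s\le M/\eta$.

Generate $\mathcal O_j$ from an $\mathbb F_{q^g}$-subspace that contains $\mathbb F_{q^s}$. Every coset of a member of $\mathcal O_j$ is then a disjoint union of lines of $AG(N/s,q^s)$. Apply Lemma 4(d) to the boundedly many values of $N/s$, and sum over the at most $N$ values of $j$. ∎

Let $\varepsilon n\le d<n$. Choose $a$ with $\varepsilon n/8<2^a\le\varepsilon n/4$, and then a multiple $N$ of $2^a$ with
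$$\varepsilon n/4\le n-N\le\varepsilon n/2.$$
The prime factors of $N$ are at most $8/\varepsilon$, and $N-c\ge\varepsilon n/2$. By Lemma 9 and Proposition 6, there is a simple design of rank at most
$$2q^{n-\delta'N}+q^{(1-\varepsilon/4)n}+\beta n^2q^{(1-\varepsilon)n},$$
where $\delta'>0$ depends only on $q$ and $\varepsilon$. With Lemma 4(a), this proves Theorem 3(a). ∎

## 8. Large d

**Proposition 10.** *The conclusion of Theorem 2 holds for $2\le c<n/2-q^4$ and large $n$, except possibly for $PG_{n-2}(n,2)$.*

*Proof.* By Proposition 6, it suffices to find covers with $u\kappa>e$. Let $c_0=c_0(q)$ be large.

*Case 1: $c\ge c_0$.* Choose $N$ of the form $2^a$ or $3\cdot2^a$ with $4c/3<N\le2c$. Then $N-c>N/4$, so Lemma 9 gives covers with $\dim C_0\le q^{(1-\delta)N}$.

The restriction of $\Delta$ to a hyperplane of $V_0$ contains the code of $AG_{N-c}(N-1,q)$, as one sees by translating a flat out of that hyperplane. Since $N-c\le N/2$, Lemma 4(a) gives $\dim\Delta\ge q^{N-3}$. Thus $\kappa\ge q^{N-4}$.

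In the projective case $u>q^4$, so $u\kappa>q^N$. In the affine case $n\le uN\le2cu$, so
$$e\le2\beta c^2q^cu<uq^{N-4}.$$

*Case 2: $2\le c<c_0$.* Let $L=c!$, $\mathbb K=\mathbb F_{q^L}$ and $N=mL$, with $m\ge2$ to be chosen. View $V_0$ as $\mathbb K^m$, with coordinates $z_1,\dots,z_m$. For $1\le\gamma\le c$, generate $\mathcal O_{N-\gamma}$ from an $\mathbb F_{q^\gamma}$-hyperplane.

Extend scalars to $\mathbb K$. Every function on $V_0$ is then a unique polynomial with all exponents less than $|\mathbb K|$. The code $C_0$ is spanned by constants and by functions
$$1-(f-b)^{q^\gamma-1}=1-\prod_{r=0}^{\gamma t-1}\bigl(f^{p^r}-b^{p^r}\bigr)^{p-1},$$
where $f=\operatorname{Tr}_{\mathbb K/\mathbb F_{q^\gamma}}\bigl(\sum_ia_iz_i\bigr)$ and $b\in\mathbb F_{q^\gamma}$.

Here $f^{p^r}$ is a linear combination of the $z_i^{p^l}$ with $0\le l<Lt$ and $l\equiv r\pmod{\gamma t}$. Expanding the product therefore produces no carries in the base-$p$ exponents. In each resulting monomial, the units digits of the exponents have sum at most $p-1$. So no monomial $z_i^{p-1}z_j$ with $i<j$ occurs in any element of $C_0$.

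For $i<j$ put
$$f_{ij}=\operatorname{Tr}(z_i)^{p-1}\operatorname{Tr}(z_j),$$
with traces taken to $\mathbb F_q$. Of the excluded monomials, $f_{ij}$ contains exactly $z_i^{p-1}z_j$. So the $f_{ij}$ are linearly independent modulo $C_0$.

Suppose $(q,c)\ne(2,2)$. Extend $\operatorname{Tr}(z_i),\operatorname{Tr}(z_j)$ to $c$ independent linear forms. The function $f_{ij}$ is constant on the cosets of their common kernel, and the sum of its values over these cosets is
$$q^{c-2}\Bigl(\sum_{x\in\mathbb F_q}x^{p-1}\Bigr)\Bigl(\sum_{x\in\mathbb F_q}x\Bigr)=0.$$
So $f_{ij}\in\Delta$, and $\kappa\ge\binom m2$. Fix $m$ with $\binom m2>\beta cq^c$. Then $u\kappa>e$ for large $n$.

For $AG_{n-2}(n,2)$, take $m=\lfloor n/2\rfloor$. Each $f_{ij}$ is the indicator of a flat of codimension 2, so it lies in the restriction of $C$ to a fibre. Hence $\dim C-\dim C'\ge\binom m2$, which exceeds $e=O(n)$. ∎

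## 9. The remaining case

**Proposition 11.** *The conclusion of Theorem 2 holds for $PG_{n-2}(n,2)$ when $n$ is large.*

*Proof.* Let $V_0=\mathbb F_4^m$, where $N=2m$ is a large constant, and let $u\to\infty$. Here $Y=V_1\setminus\{0\}$. For a given kernel of codimension 1 or 2 in $V_0$, the number of blocks through a given point of a fibre is respectively
$$a_1=2^{u-2}(2^{u-1}-1)\qquad\text{or}\qquad a_2=4^{u-1}.$$

Let $\mathcal M$ be the set of $\mathbb F_4$-hyperplanes of $V_0$. Put $S=|\mathcal M|=(2^N-1)/3$ and $\lambda'=2^{N-1}-1$. Over $\mathbb F_2$, the space $V_0$ has $S\lambda'$ subspaces of codimension 2. It has $3S$ hyperplanes, each containing exactly one member of $\mathcal M$. Fix $M_0\in\mathcal M$, and for each $M\in\mathcal M$ fix an $\mathbb F_4$-linear form $h_M$ with kernel $M$.

*Two matrices.* A generalized Hadamard matrix over $(\mathbb F_4,+)$ is a square matrix in which the difference of any two rows, and of any two columns, takes each value equally often. One exists of each order $2^a\ge4$: apply an additive surjection onto $\mathbb F_4$ to the multiplication table of $\mathbb F_{2^a}$. One exists of order 12, and Kronecker sums multiply orders [HSS, Chapter 6].

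Write $V_1=Z\oplus\mathbb F_4^r$ with $|Z|\in\{32,64\}$. Take generalized Hadamard matrices of orders $|Z|$ and $3|Z|/2$, and in each label $|Z|$ of the columns by $Z$. Form their Kronecker sums with $(a\cdot y')_{a,y'\in\mathbb F_4^r}$, and keep the columns labelled by $Y$. We obtain two matrices, with $2^u$ and $3\cdot2^{u-1}$ rows, having the following properties.

- The difference of two columns is equidistributed.
- No two rows differ by a constant, since more than a quarter of the columns were kept.
- All rows lie in the $\mathbb F_4$-space $\Lambda$ of functions $(z,y')\mapsto\psi(z)+a\cdot y'$, where $\psi$ is arbitrary. We have $\dim\Lambda\le u/2+64$.

*The design.* Keep the blocks with kernel $V_0$. Apply (4) to the blocks whose kernel is a hyperplane, letting $\tau$ take each of the three hyperplanes containing $M_0$ as a value exactly $S$ times. Delete the blocks whose kernel has codimension 2.

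For $M\in\mathcal M$ and a row $\ell$ of one of the matrices, the four sets
$$\{\langle y+x\rangle:y\in Y,\ h_M(x)=\ell(y)+b\},\qquad b\in\mathbb F_4,$$
partition the union of the fibres. Call them a *class* of direction $M$. A *full packet* consists of the classes for all rows of one matrix and all $M\in\mathcal M$. A *partial packet* is the same with $M_0$ omitted.

Put $w=\lambda'a_2+2a_1$. Since $2a_1<a_2$ and $S<\lambda'$, both $w-2Sa_1$ and $2Sa_1$ are multiples of $2^{u-1}$ that are at least $2^u$. So each is a sum of terms $2^u$ and $3\cdot2^{u-1}$. Take full packets with $w-2Sa_1$ rows in total, and partial packets with $2Sa_1$ rows in total.

This gives $S\lambda'a_2$ classes. Assign $a_2$ of them to each subspace $A$ of codimension 2, and adjoin $PG(A)$ to their sets. Insert the resulting sets as blocks. Each has $2^{n-1}-1$ points.

*Pair counts.* Each $A$ of codimension 2 again has $4a_2$ blocks, with $a_2$ through each point of a fibre. So the counts of pairs meeting $E$ are unchanged.

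A pair in different fibres lies in a block of exactly one quarter of the classes. This gives $S\lambda'a_2/4$ blocks, the same as the number deleted.

Now take a pair in one fibre, with difference $x$. Let $\nu$ be the number of members of $\mathcal M$ containing $x$. Then $x$ lies in $\lambda'\nu$ subspaces of codimension 2 and in $S+2\nu$ hyperplanes. Let $\chi=1$ if $x\in M_0$, and $\chi=0$ otherwise. The new count from the altered blocks is
$$(w\nu-2Sa_1\chi)+a_1S(1+2\chi)=a_2\lambda'\nu+a_1(S+2\nu),$$
which is the old count. So the design has the required parameters.

*Rank.* Work over $\mathbb F_4$, and write $\bar a=a^2$. On the fibres, an inserted block has indicator $1+(h_M+\ell)(\bar h_M+\bar\ell)$ with $\ell\in\Lambda$. Every other block has as indicator either a quadratic polynomial in $y$, or
$$(1+f_1(y))(1+h(x)+f_2(y)),$$
where $f_1,f_2,h$ are $\mathbb F_2$-linear and $h$ vanishes on $M_0$. So the code lies in the sum of the following spaces.

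| Space | Dimension at most |
|---|---|
| polynomials of degree $\le2$ in the binary coordinates of $y$ | $1+u+\binom u2$ |
| span of the products $h_M\bar\ell$ and $\bar h_M\ell$ | $N(u/2+64)$ |
| span of the products of $\psi(z)$ or $h(x)$ with affine functions of $y$ | $66(u+1)$ |
| functions of $x$ alone, and functions supported on $E$ | $2^{N+1}$ |

*Simplicity.* The blocks outside the packets are distinct. Apply Lemma 5 to the full packets, with the fibres as cells. Then apply it to the partial packets, with the cosets of $M_0$ in the fibres as cells.

In both applications, each block of a packet contains a quarter of each cell. Inside a fibre, the pair counts of a packet are proportional to $\nu$ or to $\nu-\chi$ respectively, and $\nu$ is constant. Its other pair counts are invariant under all permutations within fibres. So the hypotheses hold with $\rho=1/4$. Since there are at most $4^{u+N}$ blocks, the rank increases by $O(u+N)$.

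We obtain a simple design of rank at most
$$u^2/2+Nu/2+C_1u+O_N(1),$$
where $C_1$ is an absolute constant. By (1),
$$\operatorname{rk}PG_{n-2}(n,2)=1+(u+N)+\binom{u+N}{2}\ge u^2/2+Nu.$$
Choose $N>2C_1$ and let $u$ be large. ∎

**Proof of Theorem 2.** Take $\varepsilon$ from Proposition 8, which covers $d\le\varepsilon n$. Theorem 3(a) and Lemma 4(a) cover $\varepsilon n\le d\le n/2+q^4$. Propositions 10 and 11 cover the remaining values. ∎

## 10. What remains open

Our constructions do not apply when $d=1$ or $d=n-1$. These cases include projective planes and the Steiner systems studied in [KM], and they are the natural surviving form of Hamada's conjecture. Also, $AG_d(n,2)$ is a 3-design for $d\ge2$, whereas our designs with its parameters are only claimed to be 2-designs.
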